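\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Artin groups that are retracts of cocompactly cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for an arbitrary Artin group $A$, when a finite index subgroup
of $A$ is a retract of a cocompactly cubulated group. This happens exactly
when $A$ is itself cocompactly cubulated, and exactly when $A$ is a virtual
retract of a graph product of cyclic groups. In particular we prove Haettel's
conjectural classification of virtually cocompactly cubulated Artin groups.
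\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{cubulated} if it has a proper action by combinatorial
automorphisms on a CAT(0) cube complex, and \emph{cocompactly cubulated} if
the action can be chosen cocompact. A subgroup $H\le G$ is a \emph{retract} if
some homomorphism $G\to H$ restricts to the identity on $H$. It is a
\emph{virtual retract} if it is a retract of a finite index subgroup of $G$.

Let $S$ be a finite set, and let $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for
distinct $s,t\in S$. The \emph{Artin group} $A$ is generated by $S$, with a
relation $sts\cdots=tst\cdots$, with $m_{st}$ letters on each side, whenever
$m_{st}<\infty$. Such pairs $\{s,t\}$, labelled by $m_{st}$, are the edges of
the \emph{defining graph}. We call an edge \emph{heavy} if its label is at
least $3$. An endpoint $b$ of a heavy edge $\{a,b\}$ is \emph{free} if every
vertex $c\neq a$ adjacent to $b$ satisfies $m_{bc}=m_{ac}=2$.

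Huang, Jankiewicz and Przytycki \cite{HJP} classified the virtually
cocompactly cubulated Artin groups that are $2$-dimensional or have three
generators. They raised the problem of showing that every virtually
cocompactly cubulated Artin group is cocompactly cubulated. We prove this in a
stronger form: it does not help to pass to a finite index subgroup, and it
does not help to pass from there to a larger group retracting onto it.

\begin{thm}\label{thm:main}
For every Artin group $A$ the following are equivalent.
\begin{enumerate}[(i)]
\item $A$ is cocompactly cubulated,
\item $A$ has a cocompactly cubulated subgroup of finite index,
\item $A$ is a virtual retract of a graph product of finitely many cyclic
groups,
\item some finite index subgroup of $A$ is a retract of a cocompactly
cubulated group,
\item every heavy edge of the defining graph has a free endpoint, and both
endpoints are free if its label is odd.
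\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Suppose that the Artin group $A$ fails condition \textup{(v)}, for example
that $A$ is a braid group on at least four strands. Then for every group $K$,
no semidirect product $K\rtimes A$ is virtually cocompactly cubulated.
\end{cor}

\subsection{Remarks}

If $A$ is $2$-dimensional, then the free endpoints are the ones of valence
one, and (v) becomes the condition of \cite[Theorem~1.1]{HJP}. In general, (v)
holds if and only if it holds for all induced subgraphs with at most four
vertices.

The equivalence of (ii) and (v) was conjectured by Haettel \cite{Hae1}. He
proved that (v) implies (i), and we use this. He proved that (ii) implies (v)
under the hypothesis
\begin{equation}\tag{$\dagger$}
C_A(s^n)=C_A(s)\quad\text{for all }s\in S\text{ and }n\geq 1,
\end{equation}
where $C_A$ denotes the centraliser. A recent preprint \cite{OAI} asserts that
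intersections of parabolic subgroups of Artin groups are parabolic. Applied to
$\langle s\rangle\cap g\langle s\rangle g^{-1}$, this gives $(\dagger)$, so
Haettel's conjecture can also be deduced from \cite{Hae1} and \cite{OAI}. Our
proof is independent of \cite{OAI}, and uses centralisers only in Artin groups
with at most three generators.

The new statements are (iv)$\Rightarrow$(v) and (v)$\Rightarrow$(iii). The
first does not follow from Haettel's theorem, even given $(\dagger)$, since
nothing is assumed about centralisers in the cubulated group.

We do not decide which Artin groups are cubulated without cocompactness. That
problem is harder and its answer is different, since some cubulated Artin
groups fail (v), see \cite[Section~1.1]{HJP} and \cite{Hae2}.

\subsection{Earlier work}

Hagen and Przytycki \cite{HP} characterised the virtually cocompactly
cubulated graph manifold groups by the vanishing of charges. The obstruction
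in \cite{HJP} is of the same kind. It compares the centre of a two-generator
subgroup with the conjugates of its generators, and our
Lemma~\ref{lem:transfer} is the averaging statement from
\cite[Section~4.3]{HJP}. Haettel's approach \cite{Hae1} relies on the cubical
flat torus theorem of Wise and Woodhouse \cite{WW}, and so does ours.

In Section~\ref{sec:factors} we split an element into commuting factors. This
imitates the pure factors of Servatius in right-angled Artin groups
\cite{Ser}. Similar decompositions for groups acting on cube complexes appear
in the work of Genevois \cite{Gen} and Fioravanti \cite{Fio}. The retraction
in Section~\ref{sec:positive} is modelled on the canonical completion and
retraction of Haglund and Wise \cite{HW}.

\subsection{Proof outline for (iv)$\Rightarrow$(v) in Theorem~\ref{thm:main}}

Let $z$ be central in the subgroup generated by a heavy edge $\{a,b\}$. In a
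cocompactly cubulated group, a power of $z$ is a product of commuting elements
$p_j$, each of which translates along a single factor of a product of
quasilines. By averaging, each $p_j$ is also a factor of a conjugate of $a$ or
of $b$. Hence, up to powers, it commutes with the centraliser of that
conjugate.

The $p_j$ need not lie in the Artin group, but these commutation relations
survive any homomorphism. We apply the given retraction, followed by the
retractions of the pure Artin group onto three-generator subgroups. If (v)
fails, then a power of each $p_j$ becomes central or trivial, and we obtain a
contradiction.

\subsection{Organization}

Section~\ref{sec:prelim} collects facts on cube complexes.
Section~\ref{sec:factors} contains the decomposition into factors, and
Section~\ref{sec:artin} the facts on Artin groups. Theorem~\ref{thm:main} and
Corollary~\ref{cor:main} are proved in Section~\ref{sec:main}.

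\section{Preliminaries}\label{sec:prelim}

In this section and the next one, $G$ acts properly and cocompactly on a
CAT(0) cube complex $X$. Thus $X$ is locally finite and finite dimensional. We
use the CAT(0) metric $d$ and the visual boundary $\partial X$, and we refer
to \cite{BH} for background.

\begin{defn}
Two elements $g,h$ of a group \emph{power-commute} if $g^k$ commutes with
$h^l$ for some $k,l\geq1$.
\end{defn}

This relation is preserved by homomorphisms, and it is unaffected by replacing
$g$ or $h$ with a nonzero power.

\subsection{Fixed points at infinity}

An element $g\in G$ of infinite order is hyperbolic. We denote its translation
length by $|g|$ and its attracting point by $g^+\in\partial X$. Given
$\xi\in\partial X$ with Busemann function $b$, the formula
$\beta_\xi(g)=b(o)-b(go)$ does not depend on $o\in X$. It defines a
homomorphism $\beta_\xi$ from the stabiliser of $\xi$ to $\R$.

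\begin{lem}\label{lem:fix}
Let $g\in G$ have infinite order. If $u\in G$ fixes $g^+$, then $u$ commutes
with a positive power of $g$.
\end{lem}

\begin{proof}
The element $h=ugu^{-1}$ satisfies $h^+=g^+$ and $|h|=|g|$. Hence the
distances $d(g^no,h^no)$ are bounded for $n\geq0$. By properness we have
$h^{-n}g^n=h^{-n'}g^{n'}$ for some $n<n'$. Thus $h^{n'-n}=g^{n'-n}$.
\end{proof}

\subsection{Hulls and highest abelian subgroups}

For $Z\subseteq X$, let $\Hull(Z)$ be the smallest convex subcomplex
containing $Z$. Every metric neighbourhood of a convex subcomplex $K$ is
contained in a convex subcomplex at finite Hausdorff distance from $K$
\cite[Lemma~13.15]{HW}. Consequently, subsets at finite Hausdorff distance
have hulls at finite Hausdorff distance, and these hulls have the same
boundary. Convex subcomplexes of a product are products. Thus in a product the
hull of a set is the product of the hulls of its projections.

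A virtually abelian subgroup of $G$ is \emph{highest} if none of its finite
index subgroups lies in a virtually abelian subgroup of larger rank. Abelian
subgroups of $G$ are finitely generated and of rank at most $\dim X$
\cite[Chapter~II.7]{BH}. Hence every abelian subgroup has a finite index
subgroup contained in a highest abelian subgroup. A \emph{quasiline} is a
CAT(0) cube complex quasi-isometric to $\R$.

\begin{thm}[{\cite[Theorem~3.6]{WW}}]\label{thm:WW}
A highest virtually abelian subgroup of $G$ of rank $r$ acts properly and
cocompactly on a convex subcomplex $Y\subseteq X$ that is a product
$C_1\times\dots\times C_r$ of quasilines.
\end{thm}

\section{Straight factors}\label{sec:factors}

The goal of this section is Theorem~\ref{thm:factors}. Its statement does not
mention the cube complex, which will let us transport it by homomorphisms.

\begin{defn}
A point $\xi\in\partial X$ is \emph{straight} if the hull of a geodesic ray
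converging to $\xi$ has finite boundary. For $x\in G$ of infinite order and
$o\in X$, let $\Xi(x)$ be the set of straight points in
$\partial\Hull(\langle x\rangle o)$.
\end{defn}

Neither notion depends on the choice of the ray or of $o$. We have
$\Xi(x^n)=\Xi(x)$ for $n\neq0$, and $\Xi(uxu^{-1})=u\,\Xi(x)$ for $u\in G$.

\begin{lem}\label{lem:coordinates}
Let $B\le G$ be a highest abelian subgroup and let
$Y=C_1\times\dots\times C_r$ be as in Theorem~\ref{thm:WW}. Write
$\partial C_i=\{\xi_i^+,\xi_i^-\}$, viewed in $\partial Y\subseteq\partial X$.
There is a finite index subgroup $B_0\le B$ fixing all the $\xi_i^\pm$, such
that the homomorphisms $\beta_i=\beta_{\xi_i^+}|_{B_0}$ have the following
properties.
\begin{enumerate}
\item $\beta_{\xi_i^-}=-\beta_i$ on $B_0$, and $(\beta_1,\dots,\beta_r)$ maps
$B_0$ isomorphically onto a finite index subgroup of
$\prod_i\beta_i(B_0)\cong\Z^r$.
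\item The straight points of $\partial Y$ are exactly the $\xi_i^\pm$.
\item For nontrivial $x\in B_0$ we have
$\Xi(x)=\{\xi_i^\pm\mid\beta_i(x)\neq0\}$. If $\beta_i(x)\neq0$ for just one
$i$, then $x^+\in\{\xi_i^+,\xi_i^-\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Automorphisms of $Y$ permute its irreducible factors
\cite[Proposition~2.6]{CS}. Hence there is a torsion-free finite index
subgroup $B_0$ that preserves the decomposition of $Y$ and fixes both ends of
each $C_i$.

Each $C_i$ is locally finite and lies in a bounded neighbourhood of a geodesic
line. Thus its two Busemann functions are proper maps to $\R$, and their sum
is bounded. Their compositions with the projection $Y\to C_i$ are the
restrictions to $Y$ of Busemann functions of $X$ at $\xi_i^\pm$. This gives
$\beta_{\xi_i^-}=-\beta_i$. It also shows that $\beta_i(B_0)$ is discrete,
since a proper function takes only finitely many values in any bounded
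interval on the vertices of $C_i$. Moreover, if $\beta_i(x)=0$, then the
orbits of $\langle x\rangle$ in $C_i$ are bounded. If $\beta_i(x)\neq0$, then
they accumulate at both ends of $C_i$.

By properness, $(\beta_1,\dots,\beta_r)$ is injective. Since $B_0$ has rank
$r$, we obtain (1).

A geodesic ray in $Y$ projects to a ray or to a point in each $C_i$. The
boundary of its hull is the join of the boundaries of the hulls of these
projections. This join is finite exactly when only one projection is a ray,
which proves (2).

Finally, for $o\in Y$, the boundary of $\Hull(\langle x\rangle o)$ is the join
of those $\partial C_i$ for which $\beta_i(x)\neq0$. Together with (2) this
gives the first assertion of (3). The second one holds since the orbit of $x$
is then bounded in all the other factors.
\end{proof}

In particular, $\Xi(x)$ is finite for every $x\in G$ of infinite order, since
a power of $x$ lies in some $B_0$.

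\begin{thm}\label{thm:factors}
Let $G$ be cocompactly cubulated and let $z\in G$ have infinite order. There
are $n\geq1$ and pairwise commuting $p_1,\dots,p_k\in G$ with
$z^n=p_1\cdots p_k$, such that for each $j$ the following hold.
\begin{enumerate}
\item $p_j$ power-commutes with every element of $C_G(z)$.
\item There is a finite index subgroup $D_j\le C_G(z)$ containing $z^n$, and a
homomorphism $\varphi_j\colon D_j\to\R$ with $\varphi_j(z^n)\neq0$, having the
following property. If $x\in D_j$ and $\varphi_j(x)\neq0$, then $p_j$
power-commutes with every element of $G$ that commutes with $x$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $B_0$ as in Lemma~\ref{lem:coordinates} containing a positive power
$z^n$. Order the factors so that $\beta_j(z^n)\neq0$ exactly for $j\leq k$. By
Lemma~\ref{lem:coordinates}(1), after replacing $n$ with a multiple, we can
write $z^n=p_1\cdots p_k$ with $p_j\in B_0$ and $\beta_i(p_j)=0$ for
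$i\neq j$. By Lemma~\ref{lem:coordinates}(3), the point $\xi_j=p_j^+$ lies in
$\Xi(z)$, and in particular it is straight.

The group $C_G(z)$ permutes the finite set $\Xi(z)$. Thus the stabiliser $D_j$
of $\xi_j$ in $C_G(z)$ has finite index, and (1) follows from
Lemma~\ref{lem:fix}. Let $\varphi_j$ be the restriction of $\beta_{\xi_j}$ to
$D_j$. We have $z^n\in D_j$ and $\varphi_j(z^n)=\pm\beta_j(z^n)\neq0$.

Suppose that $x\in D_j$ and $\varphi_j(x)\neq0$, so that $x$ has infinite
order. We claim that $\xi_j\in\Xi(x)$. By Lemma~\ref{lem:fix}, $x$ commutes
with a power of $p_j$. Hence there is a highest abelian subgroup $B'$, with
$B_0'$ and $Y'$ as in Lemma~\ref{lem:coordinates}, such that $B_0'$ contains
positive powers of both $x$ and $p_j$. Then $\xi_j=p_j^+$ lies in
$\partial Y'$. Being straight, it is an end of a factor of $Y'$. Since
$\beta_{\xi_j}(x)\neq0$, Lemma~\ref{lem:coordinates}(3) applied to $B'$ gives
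the claim.

Now if $h$ commutes with $x$, then $h$ permutes the finite set $\Xi(x)$, so a
positive power of $h$ fixes $\xi_j$. By Lemma~\ref{lem:fix}, $h$
power-commutes with $p_j$.
\end{proof}

\section{Artin groups}\label{sec:artin}

\subsection{Background on Artin groups}

Let $W$ be the Coxeter group obtained from $A$ by adding the relations
$s^2=1$. The kernel $P$ of $A\to W$ is the \emph{pure Artin group}. For
$T\subseteq S$, let $A_T\le A$ and $W_T\le W$ be the subgroups generated by
$T$, and let $P_T=P\cap A_T$. We write $A_{ab}$ for $A_{\{a,b\}}$. By
\cite{vdL}, $A_T$ is the Artin group of the subgraph induced on $T$, and
$A_T\cap A_{T'}=A_{T\cap T'}$. The set $T$ is \emph{spherical} if $W_T$ is
finite.

The subgroups $A_T$ need not be retracts of $A$. The next lemma, due to
Godelle and Paris \cite[Theorem~2.2]{GP}, provides a substitute. We recall the
construction since we need its compatibility with inclusions.

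\begin{lem}\label{lem:pure}
There are retractions $\pi_T\colon P\to P_T$, for $T\subseteq S$, such that
$\pi_R\circ\pi_T=\pi_R$ whenever $R\subseteq T$.
\end{lem}

\begin{proof}
The group $P$ is the fundamental group of a cover of the presentation complex
of $A$. This cover has vertex set $W$, a directed edge from $w$ to $ws$ for
all $w\in W$ and $s\in S$, and a $2$-cell for each $w$ and each edge $\{s,t\}$
of the defining graph.

Write $w=w_Tw'$, where $w_T\in W_T$ and $w'$ is the shortest element of
$W_Tw$. Then $(ws)_T$ equals either $w_T$ or $w_Tt$ with $t\in T$.
Accordingly, we map the edge from $w$ to $ws$ to the vertex $w_T$, or to the
directed edge from $w_T$ to $w_Tt$. The two directed paths bounding a $2$-cell
are then mapped to the same vertex, or to the same directed edge, or to the
two paths bounding a $2$-cell. We obtain a retraction onto the analogous
complex for $T$, which induces $\pi_T$. The last assertion follows from
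$(w_T)_R=w_R$.
\end{proof}

\subsection{Two-generator Artin groups}

Let $\{a,b\}$ be an edge with label $m$. The element $z_{ab}=(ab)^m$ is
central in $A_{ab}$ and has infinite order. No nontrivial power of $z_{ab}$ is
a power of $a$ or of $b$. If $m\geq3$, then $A_{ab}$ has a finite index
subgroup $F\times\Z$, where $F$ is free and nonabelian
\cite[Section~4.2]{HJP}. Its factor $\Z$ is commensurable with
$\langle z_{ab}\rangle$. If $m$ is odd, then $a$ and $b$ are conjugate in
$A_{ab}$.

\begin{lem}\label{lem:transfer}
Let $H\le A_{ab}$ have finite index, and let $\varphi\colon H\to\R$ be a
homomorphism that is nonzero on some $z_{ab}^n\in H$. Then there are
$s\in\{a,b\}$, $g\in A_{ab}$ and $l\geq1$ such that $gs^lg^{-1}\in H$ and
$\varphi(gs^lg^{-1})\neq0$. If $m_{ab}$ is odd, then we can prescribe $s$.
\end{lem}

\begin{proof}
Let $V\colon A_{ab}\to\R$ be the transfer of $\varphi$. Thus $V$ is a
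homomorphism, and $V(u)$ is a sum of terms $\varphi(gu^lg^{-1})$, one for each
orbit of $\langle u\rangle$ on the cosets of $H$, where $l$ is the length of
the orbit. Since $z_{ab}^n$ is central, we have
$V(z_{ab}^n)=[A_{ab}:H]\,\varphi(z_{ab}^n)\neq0$. Hence $V(a)\neq0$ or
$V(b)\neq0$, and one of the corresponding terms is nonzero. If $m_{ab}$ is
odd, then $V(a)=V(b)$.
\end{proof}

\subsection{Three-generator Artin groups}

\begin{lem}\label{lem:nonspherical}
Suppose that $T=\{a,b,c\}$ is not spherical and that $\{a,b\}$ is a heavy
edge. Let $s\in\{a,b\}$ be adjacent to $c$ and let $g\in A_{ab}$. If
$u\in A_T$ power-commutes with $gz_{sc}g^{-1}$ and with every element of
$A_{ab}$, then $u$ has finite order.
\end{lem}

\begin{proof}
We first show that for $k\neq0$ the centraliser of $z_{ab}^k$ in $A_T$ is
$A_{ab}$. The group $A_T$ is $2$-dimensional, so its Deligne complex carries
an invariant CAT(0) metric \cite{CD}. This complex is the geometric
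realisation of the poset of cosets $hA_R$, with $h\in A_T$ and $R\subseteq T$
spherical. The stabiliser of a simplex fixes it pointwise. Let $v$ be the
vertex $A_{ab}$. A simplex properly containing $v$ has stabiliser contained in
a conjugate of $\langle a\rangle$ or $\langle b\rangle$ by an element of
$A_{ab}$, so it is not fixed by $z_{ab}^k$. Since fixed-point sets are convex,
$v$ is the only fixed point of $z_{ab}^k$. Hence the centraliser of $z_{ab}^k$
fixes $v$, as required.

Since $u$ power-commutes with $z_{ab}$, a positive power of $u$ lies in
$A_{ab}$, and a further power lies in $F\times\Z$. That power power-commutes
with every element of $F$, so it lies in the factor $\Z$. Thus
$u^l=z_{ab}^k$ for some $l\geq1$ and $k\in\Z$.

Suppose that $k\neq0$. Then $z_{ab}$ power-commutes with $gz_{sc}g^{-1}$, and
so a positive power of $gz_{sc}g^{-1}$ lies in $A_{ab}$. Hence a positive
power of $z_{sc}$ lies in $A_{ab}\cap A_{sc}=\langle s\rangle$, which is
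impossible. Therefore $k=0$.
\end{proof}

\begin{lem}\label{lem:spherical}
Let $T=\{a,b,c\}$, where $m_{ab}=3$, $m_{ac}=2$ and $m_{bc}\in\{3,4,5\}$.
\begin{enumerate}
\item The centre of $A_T$ meets $A_{ab}$ trivially.
\item Let $g\in A_{ab}$. If $u\in A_T$ power-commutes with $a$, $b$ and
$gcg^{-1}$, then a positive power of $u$ is central in $A_T$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is \cite[Lemma~6.1(ii)]{HJP}.

The set $T$ is spherical, so $A_T$ satisfies $(\dagger)$, see \cite{Hae1}.
Choose $k\geq1$ such that $u^k$ commutes with $a^k$, $b^k$ and $gc^kg^{-1}$.
By $(\dagger)$, $u^k$ commutes with $a$ and $b$, and hence with $g$. Thus it
commutes with $c^k$, and by $(\dagger)$ with $c$.
\end{proof}

\section{The main theorem}\label{sec:main}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iv) of
Theorem~\ref{thm:main} are immediate. Graph products of finitely many cyclic
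groups are cocompactly cubulated \cite{RW}, and hence so are their finite
index subgroups. This gives (iii)$\Rightarrow$(iv).

For (v)$\Rightarrow$(i) we use Haettel's theorem \cite{Hae1} that $A$ is
cocompactly cubulated under the following two conditions.
\begin{itemize}
\item If $m_{ab}$ is odd and $c\neq a,b$, then
$m_{ac}=m_{bc}\in\{2,\infty\}$.
\item The heavy edges with even labels can be oriented so that for each such
edge $a\to b$ and each $c\neq a,b$ one of the following holds:
$m_{ac}=m_{bc}=2$; or $m_{bc}=\infty$ and $m_{ac}\in\{2,\infty\}$; or
$m_{bc}=\infty$ and $\{a,c\}$ is a heavy edge with even label, oriented
$a\to c$.
\end{itemize}
The first condition says that both endpoints of an edge with odd label are
free. For the second one, orient each heavy edge with even label towards a
free endpoint. If $a\to b$ is such an edge and $\{a,c\}$ is another heavy
edge, then $a$ is not a free endpoint of $\{a,c\}$. So by (v) this edge has an
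even label and is oriented $a\to c$. Thus (v) implies both conditions.

It remains to prove (v)$\Rightarrow$(iii) and (iv)$\Rightarrow$(v).

\subsection{Implication (v)$\Rightarrow$(iii)}\label{sec:positive}

\begin{thm}\label{thm:retract}
If $A$ satisfies \textup{(v)}, then $A$ is a virtual retract of a graph
product of finitely many cyclic groups.
\end{thm}

\begin{proof}
\emph{Step 1. A presentation of $A$.}
We call a heavy edge \emph{even} or \emph{odd} according to its label. In each
even edge $e$, with label $2k_e$, choose a free endpoint $b_e$. Call the other
endpoint $a_e$ the \emph{base} of $e$, and set $x_e=a_eb_e$. A free endpoint
of a heavy edge lies in no other heavy edge. Call a vertex \emph{plain} if it
is not one of the $b_e$ and does not lie in an odd edge. All bases are plain.

Let $I$ be the set of all heavy edges and all plain vertices. For $i\in I$
define a subgroup $H_i\le A$ and a vertex $v_i$ as follows.
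\begin{itemize}
\item For an even edge $e$, let $H_e=\langle x_e\rangle$ and $v_e=b_e$.
\item For an odd edge $e$, let $H_e=A_e$ and let $v_e$ be either endpoint.
\item For a plain vertex $s$, let $H_s=\langle s\rangle$ and $v_s=s$.
\end{itemize}
For distinct $i,j\in I$ write $i\perp j$ if $m_{v_iv_j}=2$. By freeness, if
$i\perp j$, then every vertex of $i$ is joined to every vertex of $j$ by an
edge labelled $2$. In particular $H_i$ commutes with $H_j$, and
\begin{equation}\label{eq:base}
\text{if $e$ is an even edge and $j\perp e$, then $j\perp a_e$.}
\end{equation}
Since $e\not\perp a_e$, it follows that two even edges with a common base are
not related by $\perp$.

Substitute $b_e=a_e^{-1}x_e$ in the standard presentation. The relation of an
even edge becomes $[a_e,x_e^{k_e}]=1$. By \eqref{eq:base}, the relations of
the edges labelled $2$ follow from the relations $[H_i,H_j]=1$ for $i\perp j$.
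Hence $A$ is the quotient of the free product of the $H_i$ by the relations
\[
[H_i,H_j]=1\quad(i\perp j),\qquad [a_e,x_e^{k_e}]=1\quad(e\text{ even}).
\]

\emph{Step 2. The graph product.}
We embed each $H_i$ with finite index in a group $G_i$.
\begin{itemize}
\item For a plain vertex $s$, let $G_s=H_s$.
\item For an even edge $e$, let
$G_e=\langle t_e\rangle\times\langle y_e\rangle\cong\Z\times\Z/k_e$, and
identify $x_e$ with $t_ey_e$.
\item For an odd edge $e$ with label $m$, we have
$H_e=\langle u,w\mid u^2=w^m\rangle$. Let
$G_e=\langle t\rangle\times(\langle y\rangle*\langle y'\rangle)
\cong\Z\times(\Z/2*\Z/m)$, and identify $u$ with $t^my$ and $w$ with $t^2y'$.
This is injective on the central subgroup $\langle u^2\rangle$ and induces an
isomorphism $H_e/\langle u^2\rangle\to\Z/2*\Z/m$. So it is an embedding with
image of finite index.
\end{itemize}
Let $G$ be the quotient of the free product of the $G_i$ by the relations
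\[
[G_i,G_j]=1\quad(i\perp j),\qquad [a_e,t_e]=1\quad(e\text{ even}).
\]
Then $G$ is a graph product of finitely many cyclic groups. Since
$x_e^{k_e}=t_e^{k_e}$, the inclusions $H_i\le G_i$ extend to a homomorphism
$\iota\colon A\to G$.

\emph{Step 3. An action of $G$ with a cocycle.}
Let $Q_i=H_i\backslash G_i$, and denote the trivial coset by $0$. Choose coset
representatives $\tau(q)\in G_i$ with $\tau(0)=1$. For an even edge $e$ we use
the representatives $y_e^{\,l}$, and thereby identify $Q_e$ with $\Z/k_e$.

A \emph{state} is a tuple $q\in\prod_iQ_i$ such that the elements of
$\supp q=\{i\mid q_i\neq0\}$ are pairwise related by $\perp$. Note that
$\supp q$ consists of heavy edges. We say that $i\in I$ is \emph{active} at
$q$ if each $e\in\supp q$ is equal to $i$, or satisfies $e\perp i$, or is an
even edge with base $i$.

For $g\in G_i$ we define a state $qg$ and an element $\omega(q,g)\in A$.
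\begin{itemize}
\item If $i$ is not active at $q$, then $qg=q$ and $\omega(q,g)=1$.
\item If $i$ is an active heavy edge, then $qg$ is obtained from $q$ by
replacing $q_i$ with $q_ig$, and
$\omega(q,g)=\tau(q_i)\,g\,\tau(q_ig)^{-1}\in H_i$. The tuple $qg$ is a state,
since all the elements of $\supp q$ other than $i$ are related to $i$ by
$\perp$.
\item If $i$ is an active plain vertex, then $qg=q$. There is at most one even
edge $e\in\supp q$ with base $i$. If there is one, then
$\omega(q,g)=x_e^{q_e}gx_e^{-q_e}$, which is well defined since $x_e^{k_e}$
commutes with $a_e$. Otherwise $\omega(q,g)=g$.
\end{itemize}
Whether $i$ is active does not depend on $q_i$. Hence these formulas define a
right action of $G_i$ on the set of states, and
\begin{equation}\label{eq:cocycle}
\omega(q,gg')=\omega(q,g)\,\omega(qg,g').
\end{equation}
They extend uniquely to an action of the free product of the $G_i$ and a map
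$\omega$ satisfying \eqref{eq:cocycle}. To see that both descend to $G$, we
check for each defining relation $gg'=g'g$ of $G$ that $qgg'=qg'g$ and
$\omega(q,gg')=\omega(q,g'g)$.

First let $g\in G_i$ and $g'\in G_j$ with $i\perp j$. Changing $q_j$ affects
neither the activity of $i$ nor $\omega(q,g)$, since $j$ is not an even edge
with base $i$. The same holds with $i$ and $j$ interchanged. Thus $g$ and $g'$
commute on states, and it suffices to show that $\omega(q,g)$ commutes with
$\omega(q,g')$. We can assume that both $i$ and $j$ are active. Then
$\omega(q,g)\in\langle H_i,H_e\rangle$, where $e\in\supp q$ has base $i$, and
$H_e$ is omitted if there is no such $e$. Similarly
$\omega(q,g')\in\langle H_j,H_{e'}\rangle$. Since $j$ is active and is neither
$e$ nor its base, we have $e\perp j$. Likewise $e'\perp i$. Finally
$e\perp e'$, since they are distinct elements of $\supp q$. So the two
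subgroups commute.

Now consider the relation $[a,t]=1$, where $a=a_e$ and $t=t_e$, and write
$x=x_e$. The element $a$ fixes all states. If $e$ is not active at $q$, then
$qt=q$ and $\omega(q,t)=1$, so there is nothing to check. Suppose that $e$ is
active. By \eqref{eq:base}, all the elements of $\supp q$ other than $e$ are
related to $a$ by $\perp$. Hence $a$ is active at $q$ and at $qt$. Let
$l=q_e$. Then $(qt)_e=l-1$ and $\omega(q,t)=y_e^{\,l}\,t\,y_e^{1-l}=x$.
Therefore
\[
\omega(q,at)=x^lax^{-l}\cdot x=x\cdot x^{l-1}ax^{1-l}=\omega(q,ta).
\]

\emph{Step 4. The retraction.}
Let $G_0\le G$ be the stabiliser of the state $0$. It has finite index, and by
\eqref{eq:cocycle} the formula $\rho(g)=\omega(0,g)$ defines a homomorphism
$\rho\colon G_0\to A$. Every $i$ is active at $0$, and each $h\in H_i$ fixes
$0$ and satisfies $\omega(0,h)=h$. Thus $\iota(A)\le G_0$ and
$\rho\circ\iota$ is the identity of $A$.
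\end{proof}

\subsection{Implication (iv)$\Rightarrow$(v)}

\begin{thm}\label{thm:obstruction}
If a finite index subgroup of $A$ is a retract of a cocompactly cubulated
group, then $A$ satisfies \textup{(v)}.
\end{thm}

\begin{proof}
Let $A'\le A$ have finite index, and let $\rho\colon G\to A'$ be a retraction
of a cocompactly cubulated group. Replacing $A'$ with $A'\cap P$ and $G$ with
its preimage would not preserve finite index when $W$ is infinite. We
therefore keep $A'$, and arrange instead that the relevant elements of $A'$
are pure, in the claim below.

\smallskip
\noindent\emph{Claim. Let $\{a,b\}$ be a heavy edge. There are pairwise
commuting $q_1,\dots,q_k\in A$ whose product is a positive power of $z_{ab}$,
and there are $s_j\in\{a,b\}$ and $g_j\in A_{ab}$, such that $q_j$
power-commutes with
\begin{enumerate}[(a)]
\item every element of $A_{ab}$, and
\item $g_jhg_j^{-1}$ for every $h\in A$ commuting with $s_j$.
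\end{enumerate}
If $m_{ab}$ is odd, then we can take all the $s_j$ equal to a prescribed
endpoint.}

\smallskip
Let $z\in A'$ be a positive power of $z_{ab}$. Apply Theorem~\ref{thm:factors}
to $z\in G$, and set $q_j=\rho(p_j)$. These elements commute and their product
is $z^n$. Every element of $A_{ab}$ has a positive power in
$A_{ab}\cap A'\le C_G(z)$. So (a) follows from Theorem~\ref{thm:factors}(1) by
applying $\rho$.

The subgroup $A_{ab}\cap A'\cap D_j$ has finite index in $A_{ab}$. By
Lemma~\ref{lem:transfer} applied to $\varphi_j$, it contains an element
$x=g_js_j^lg_j^{-1}$ with $\varphi_j(x)\neq0$, where $s_j$ can be prescribed
if $m_{ab}$ is odd. If $h$ commutes with $s_j$, then a positive power of
$g_jhg_j^{-1}$ lies in $A'$ and commutes with $x$. By
Theorem~\ref{thm:factors}(2) it power-commutes with $p_j$. Applying $\rho$
gives (b), and the claim is proved.

To use Lemma~\ref{lem:pure} we need retractions that are defined on the
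$q_j$. For $T\subseteq S$ let $\widetilde A_T\le A$ be the preimage of $W_T$.
The map $w\mapsto w_T$ is $W_T$-equivariant, but the $q_j$ need not lie in
$\widetilde A_T$. They do, however, commute with a power of each element of
$A_{ab}$ after passing to powers, and this is enough by the following
observation.

\smallskip
\noindent\emph{Observation. Let $T\subseteq S$, let $q\in A$, and let
$\pi_T(q)\in A_T$ be the element read along the projection, from the proof of
Lemma~\ref{lem:pure}, of a path from $1$ spelling $q$. Suppose that $q$ fixes
a root of $W_T$ in the geometric representation, for each root in a set
spanning the roots of $W_T$. Then the image of $q$ in $W$ is the shortest
element of its $W_T$-coset and centralises $W_T$. On the subgroup $N_T\le A$
of all such $q$, the map $\pi_T$ is a homomorphism to $P_T$.}

\smallskip
Indeed, an element $w\in W$ fixing the simple roots of $W_T$ satisfies
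$(wv)_T=v_T$ for all $v\in W$, since $v_T$ is determined by the walls of $W_T$
separating $v$ from $1$. The projection of the complex in
Lemma~\ref{lem:pure} is therefore invariant under left multiplication by $w$.
It follows that $\pi_T$ is a homomorphism on $N_T$, and $N_T$ contains $P$. We
still have $\pi_R\circ\pi_T=\pi_R$ on $N_T$, for $R\subseteq T$.

We next show that suitable powers of the $q_j$ lie in such subgroups. Let $P$
act trivially, and let $A$ act through $W$, on the free abelian group with
basis the set of reflections of $W$. Counting the edges of a loop that cross
each wall, with sign $+1$ when traversed in their own direction and $-1$
otherwise, defines an $A$-equivariant homomorphism $\chi$ from $P$ to this
group. For $s\in S$, the element $\chi(s^2)$ is twice the reflection $s$. For
an edge $\{s,c\}$, the element $\chi(z_{sc})$ is twice the sum of the
reflections of $W_{\{s,c\}}$. Hence an element of $A$ commuting with a power
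of $s$, or of $z_{sc}$, permutes the corresponding finite set of reflections,
and a positive power of it fixes their roots. The same applies to conjugates
of $s$ and $z_{sc}$. Consequently:
\begin{itemize}
\item[$(*)$] if $q$ power-commutes with $a$, $b$ and $gz_{sc}g^{-1}$, where
$g\in A_{ab}$ and $s\in\{a,b\}$ is adjacent to $c$, then a positive power of
$q$ lies in $N_T$ for $T=\{a,b,c\}$.
\end{itemize}
Here we used that the roots of $a$, $b$ and of the conjugate of $W_{\{s,c\}}$
by $g$ span the roots of $W_T$. We are free to replace all the $q_j$ with a
common positive power.

Suppose now that (v) fails. We distinguish two cases.

\emph{Case 1. There is $T=\{a,b,c\}$ as in Lemma~\ref{lem:spherical}.}
Apply the claim to $\{a,b\}$ with all $s_j=a$. By (a) and (b), each $q_j$
power-commutes with $a$, $b$, $g_jcg_j^{-1}$ and $g_jz_{ac}g_j^{-1}$. By
$(*)$, we can assume that $q_j\in N_T$. Since $T$ is spherical, every element
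of $A_T$ has a positive power in $P_T$, which is fixed by $\pi_T$. Thus
$\pi_T(q_j)$ power-commutes with $a$, $b$ and $g_jcg_j^{-1}$. By
Lemma~\ref{lem:spherical}(2), it has a positive power that is central in
$A_T$. The $\pi_T(q_j)$ commute, and their product is a positive power of
$z_{ab}$, since $z_{ab}\in P_T$. Hence a positive power of $z_{ab}$ is central
in $A_T$. This contradicts Lemma~\ref{lem:spherical}(1).

\emph{Case 2. There is no such $T$.}
Then every spherical triple has two edges labelled $2$. Let $\{a,b\}$ be a
heavy edge violating (v). Either neither of its endpoints is free, or its
label is odd and one of its endpoints is not free. In both situations we can
apply the claim so that no $s_j$ is free. Thus for each $j$ there is a vertex
$c_j\neq a,b$ adjacent to $s_j$, such that $m_{ac_j}$ and $m_{bc_j}$ are not
both equal to $2$. The triple $T_j=\{a,b,c_j\}$ is not spherical.

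The element $z_{s_jc_j}$ commutes with $s_j$. By (a), (b) and $(*)$ we can
assume that $q_j\in N_{T_j}$. Every element of $A_{ab}$, as well as
$g_jz_{s_jc_j}g_j^{-1}$, has a positive power in $P_{T_j}$. Hence
$\pi_{T_j}(q_j)$ power-commutes with all these elements, and by
Lemma~\ref{lem:nonspherical} it has finite order.

Let $R=\{a,b\}$. All the $q_j$ lie in $N_R$, and each
$\pi_R(q_j)=\pi_R(\pi_{T_j}(q_j))$ has finite order. These elements commute,
so their product has finite order. But this product is a positive power of
$z_{ab}$, since $z_{ab}\in P_R$. This is a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that $G\le K\rtimes A$ has finite index and is cocompactly cubulated.
Let $\rho\colon K\rtimes A\to A$ be the projection and let $A'=G\cap A$, which
has finite index in $A$. Then $G\cap\rho^{-1}(A')$ has finite index in $G$ and
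retracts onto $A'$. So $A$ satisfies (iv), and hence (v). Finally, a braid
group on at least four strands fails (v), since its defining graph has two
edges labelled $3$ with a common vertex.
\end{proof}

\end{document}
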